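# The φ⁴ model has no small single-bump breathers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1987 Segur and Kruskal argued, by formal asymptotics and numerics, that the φ⁴ model has no small breathers with frequency just below the mass. We prove this for single-bump breathers, and for every focusing Klein–Gordon equation whose potential is a polynomial of degree at most four. A Borel-plane argument shows that a sequence of breathers would force infinitely many explicit resonance residues to vanish exactly. Reduction modulo large primes shows that they do not.

## 1. Results

We study real solutions of

$$u_{tt}-u_{xx}+u+N(u)=0,\qquad N(u)=\sum_{j=2}^d g_ju^j,\qquad \gamma:=\tfrac{10}{3}g_2^2-3g_3>0. \tag{1}$$

Under the focusing condition $\gamma>0$ there are formal solutions, to all orders in $\varepsilon$, of the form

$$u\approx 2\varepsilon\alpha\,\operatorname{sech}(\varepsilon x)\cos\omega t,\qquad \omega^2=1-\varepsilon^2,\quad \alpha=\sqrt{2/\gamma}.$$

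The φ⁴ model $\phi_{tt}-\phi_{xx}=\frac12(\phi-\phi^3)$, written about its vacuum as $\phi=1+u$, has $N=\frac32u^2+\frac12u^3$ and $\gamma=6$.

A *breather* of frequency $\omega$ is a nonzero solution, $2\pi/\omega$-periodic in $t$, such that $x\mapsto(u,u_x)(x,\cdot)$ is continuous into $H^1\times L^2$ of the circle and tends to $0$ as $|x|\to\infty$. Let $\rho(x)$ be the root mean square of $u(x,\cdot)$. For $0<\sigma<1$, the breather is *$\sigma$-single-bump* if

$$\rho(x_2)\ge\sigma\min\{\rho(x_1),\rho(x_3)\}\quad\text{whenever }x_1<x_2<x_3 .$$

Up to the choice of norm, this is the notion used in [7]. No symmetry or decay rate is assumed.

**Theorem 1.** *Let $N=g_2u^2+g_3u^3$ with $\gamma>0$, and let $0<\sigma<1$. There is $\delta>0$ such that (1) has no $\sigma$-single-bump breather with $1-\delta<\omega<1$ and $\sup|u|<\delta$.*

This covers the φ⁴ model and the equations with $N=-u^3$ and $N=-u^2$.

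### Previous results

- Segur and Kruskal [13] found an exponentially small obstruction for φ⁴. Their argument and its refinements, such as [6], are formal and numerical.
- Denzler [4, 5] and Birnir–McKean–Weinstein [2] proved that the sine-Gordon breather family does not persist under small perturbations of the equation. Kichenassamy [8] singled out sine-Gordon among equations with breathers of a particular series form.
- The strongest nonexistence theorem known to me is that of Gomide, Guardia, Seara and Zeng [7]. For **odd** analytic nonlinearities they exclude small single-bump breathers of every frequency, **provided** a Stokes constant is nonzero. They show that this proviso holds generically, and suggest computer assistance to check it for a given equation. The φ⁴ nonlinearity is not odd about its vacuum, so it lies outside their theorem.
- Kowalczyk and Martel [9] describe the structure of hypothetical small breathers for a related class of equations.

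Theorem 1 needs neither oddness nor a nonvanishing hypothesis. It does not treat multi-bump breathers or frequencies away from $1$, and it does not establish the radiation rate computed in [13].

### The two halves of the proof

Following [8], consider exponential series. Put $s=\varepsilon^2$, $X=e^{-\varepsilon x+i\omega t}$ and $Y=e^{-\varepsilon x-i\omega t}$. A series $F=X+Y+\sum_{m+n\ge2}F_{m,n}X^mY^n$ solves (1) formally when

$$Q_{m,n}F_{m,n}=[X^mY^n]N(F),\qquad Q_{m,n}=(m-n)^2-1+4mns. \tag{2}$$

This defines rational functions $F_{m,n}(s)$. For $mn\neq0$, let $s_{m,n}$ be the zero of $Q_{m,n}$. It is negative when $|m-n|\ge2$, whereas our breathers have $s>0$.

**Theorem 2.** *Let $N$ be any polynomial as in (1). Suppose there are $\sigma$-single-bump breathers $u^{(j)}$ with $\omega_j\to1^-$ and $\sup|u^{(j)}|\to0$. Then, for each $k\ge2$ and all large $m$, the function $F_{m,m+k}$ has no pole at $s_{m,m+k}$.*

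**Theorem 3.** *Let $N=g_2u^2+g_3u^3\not\equiv0$. For some $k\in\{2,3\}$ and infinitely many $m$, the function $F_{m,m+k}$ has a pole at $s_{m,m+k}$.*

Theorem 1 follows at once.

The starting point is Kristiansen's treatment of saddle-nodes [10]. He solves the Borel-transformed equation in a norm of Bonckaert–De Maesschalck type [3], adapted to capture the singularity in the Borel plane. As in [11, 12], that singularity governs the resonances that accumulate at the bifurcation. We adapt the norm to the singularities of (1) and use this link in reverse: the resonances detect the singularity. Number-theoretic arguments were used for a different breather obstruction in [5].

**Notation.** Put $\tau=\omega t$ and $\mathbf e=e^{i\tau}+e^{-i\tau}$. Subscripts $k$ denote Fourier modes in $\tau$, and $|f|=\sum_k|f_k|$. The projection onto the modes $\pm1$ is $\Pi$, and $\Pi^\perp=1-\Pi$. Let $\Lambda$ be the multiplier $\Lambda_k=k^2(1-\varepsilon^2)-1$, and put $\mu_k=\sqrt{k^2-1}$. Then (1) reads $u_{xx}+\Lambda u=N(u)$. At $\varepsilon=0$,

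$$\big[2g_2^2\,\mathbf e\,\Lambda^{-1}\mathbf e^2+g_3\mathbf e^3\big]_1=-\gamma. \tag{3}$$

## 2. A deformed Borel convolution

For a compact interval $I\subset[-\pi/6,\pi/6]$, possibly a point, and $0<h\le\frac12$, set

$$\Omega(I,h)=\bigcup_{\theta\in I}\{\xi:|\operatorname{Im}(e^{-i\theta}\xi)|<h\},$$

$$S(I)=\{\varepsilon:0<|\varepsilon|<r_0,\ |\arg\varepsilon-\theta|<\tfrac\pi2-\nu\text{ for all }\theta\in I\}.$$

Here $\nu>0$ is small and fixed, and $r_0$ is decreased as needed.

A *mode-$k$ function* is a holomorphic function $f$ on $\Omega(I,h)$, of at most exponential growth, with $f(-\xi)=(-1)^{k+1}f(\xi)$. Put

$$\mathsf n_k(t)=\frac1{(-1)^ke^{\pi t}-1}.$$

For $f,g$ of modes $k,l$, write $\Phi(\eta)=f(\eta)g(\xi-\eta)$. For $\varepsilon\in S(I)$ and $\xi$ in the strip of direction $\theta$, define

$$(f\circledast g)(\xi)=\int_0^\xi\Phi\,d\eta+\int_0^{e^{i\theta}\infty}\Big\{\mathsf n_k(\tfrac\eta\varepsilon)[\Phi(\eta)-\Phi(-\eta)]+\mathsf n_l(\tfrac\eta\varepsilon)[\Phi(\xi-\eta)-\Phi(\xi+\eta)]\Big\}d\eta. \tag{4}$$

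Rotating the ray shows that different $\theta$ give the same germ at $0$. Thus (4) defines a mode-$(k+l)$ function, and the product commutes with restriction of the domain. We write $\circledast=*+\Theta_\varepsilon$, where $*$ is the first term, the usual Borel convolution. Set $\Theta_0=0$.

**Lemma 4.**

*(a) Let $\varepsilon>0$ be small. Let $\mathrm{ch}_k(\xi)$ be $\cosh\frac{\pi\xi}{2\varepsilon}$ for odd $k$ and $\sinh\frac{\pi\xi}{2\varepsilon}$ for even $k$. For $x$ within distance $1/\varepsilon$ of $e^{-i\theta}\mathbb R$, put*

$$\mathcal Ff(x)=\int_{e^{i\theta}\mathbb R}\frac{f(\xi)e^{i\xi x}}{2\,\mathrm{ch}_k(\xi)}\,d\xi .$$

*Then $\mathcal Ff$ is even and $\mathcal F(f\circledast g)=\mathcal Ff\cdot\mathcal Fg$. For odd $k$, $\mathcal F1=\varepsilon\operatorname{sech}\varepsilon x$.*

*(b) Let $\varepsilon\in S(I)$, $n\ge1$, $n\equiv k+l\pmod 2$ and $in\varepsilon\in\Omega(I,h)$. Then*

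$$(f\circledast g)(in\varepsilon)=2i\varepsilon\sum_{0<j<n,\ j\equiv k\ (2)}f(ij\varepsilon)\,g(i(n-j)\varepsilon).$$

*Proof.* (a) The integral converges because $\frac\pi2\cos\theta>1$. By the hyperbolic addition formulas, $\mathcal Ff\cdot\mathcal Fg$ is the transform of

$$\tfrac12\int_{e^{i\theta}\mathbb R}[\mathrm{th}_k(\eta)+\mathrm{th}_l(\xi-\eta)]\,\Phi(\eta)\,d\eta .$$

Here $\mathrm{th}_k(\eta)=1+2\mathsf n_k(\eta/\varepsilon)$ is the odd function $\tanh\frac{\pi\eta}{2\varepsilon}$ or $\coth\frac{\pi\eta}{2\varepsilon}$. Splitting off the two sign functions gives (4).

(b) This is the Abel–Plana formula. Integrate $\mathsf n_k(\eta/\varepsilon)\Phi(\eta)$ around the parallelogram with vertices $\pm Te^{i\theta}$ and $in\varepsilon\pm Te^{i\theta}$. We have $\mathsf n_k(-t)=-1-\mathsf n_k(t)$ and $\mathsf n_k(t+in)=\mathsf n_l(t)$, so the integral tends to (4) as $T\to\infty$. The poles of $\mathsf n_k(\eta/\varepsilon)$ are at $ij\varepsilon$ with $j\equiv k$, and have residue $\varepsilon/\pi$. Those with $j=0,n$ are cancelled by the oddness of $f$ or $g$. ∎

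Let $L$ be a large integer and $R=L^2$. Our weights are

$$w_n(r)=R\sum_{j\ge n}\frac{(Rr)^j}{(j+2)!}.$$

Comparison of coefficients gives, for $r\ge0$,

$$w_n*w_{n'}\le8w_{n+n'+1},\quad \frac{w_{n+2}}{r^2}\le\frac{R^2w_n}{(n+3)^2},\quad w_0'\le Rw_0,\quad w_n\ge C_n^{-1}R^{n+1}r^ne^{Rr/2}. \tag{5}$$

The first inequality uses $\sum_{i+j=n}\frac1{(i+1)(i+2)(j+1)(j+2)}\le\frac8{(n+2)(n+3)}$.

Consider series $U=\sum_kU_k(\xi)e^{ik\tau}$, where $U_k=U_{-k}$ is a mode-$k$ function. Put

$$\|U\|_w=\sum_k\sup_\xi\frac{|U_k(\xi)|}{w(|\xi|)},\qquad\|U\|_n=\|U\|_{w_n}.$$

Let $\mathcal B$ be the Banach space with norm $\|\cdot\|_0$. Define $N_\varepsilon(U)=\sum g_jU^{\circledast j}$, with powers bracketed from the right. By Lemma 4(a), the Borel form of (1) is

$$(\Lambda-\xi^2)U=N_\varepsilon(U). \tag{E$_\varepsilon$}$$

## 3. Solving the Borel equation

Say that $\Omega(I,h)$ has *type $K\ge1$* if

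$$\mu_K|\sin\theta|<h<\mu_{K+1}|\sin\theta|\quad\text{for all }\theta\in I.$$

For small $\varepsilon$, such a domain contains the zeros of $\Lambda_k-\xi^2$ for $1\le|k|\le K$. For all other $k$ we have $|\Lambda_k-\xi^2|\ge c(1+k^2)$ on it.

We remove the singularities at these zeros by counterterms. Define

$$(D_\varepsilon f)_k=\frac{f_k-\lambda_k\chi_k}{\Lambda_k-\xi^2},\qquad 
\chi_k=\begin{cases}1,&|k|=1,\\ w_L(\xi)-(-1)^kw_L(-\xi),&2\le|k|\le K,\\0,&\text{otherwise.}\end{cases}$$

For $1\le|k|\le K$, the constant $\lambda_k$ is chosen so that the numerator vanishes at $\pm\sqrt{\Lambda_k}$. By the maximum principle near these points, $D_\varepsilon$ is bounded on $\mathcal B$ and holomorphic in a full disc about $\varepsilon=0$. We shall solve

$$U=D_\varepsilon N_\varepsilon(U). \tag{6}$$

Lemma 4(b) with $n=1$ gives $N_\varepsilon(U)_1(i\varepsilon)=0$, and this also holds at $\varepsilon=0$. So a solution of (6) solves (E$_\varepsilon$) exactly when the *obstructions*

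$$c_k=N_\varepsilon(U)_k\big(\sqrt{\Lambda_k}\big),\qquad 2\le k\le K,$$

vanish. Conversely, every solution of (E$_\varepsilon$) in $\mathcal B$ solves (6).

Let $T_U$ be the derivative of $D_0N_0$ at $U$. Put $\mathcal B_{-1}=\mathcal B$ and

$$\mathcal B_n=\{W\in\mathcal B:\Pi W=O(\xi^n),\ \Pi^\perp W=O(\xi^{n+1})\}.$$

On $\mathcal B_M$, with $M\ge2$ and $L\ge M^2$, we use the norm

$$\|W\|_\star=\|\Pi W\|_M+\frac RM\|\Pi^\perp W\|_{\tilde w},\qquad\tilde w=w_{M+1}+Lw_L .$$

By the Schwarz lemma it is equivalent to $\|\cdot\|_0$ on $\mathcal B_M$. Also $\|W\|_M\le\|W\|_\star$. The term $Lw_L$ absorbs the loss at the singularities $\pm\mu_k$.

**Lemma 5.** *Fix a domain of type $K$ and a constant $C_0$. There is $M$ such that, for all large $L$, the bound $\|U-\alpha\mathbf e\|_1\le C_0R^{-2}$ implies $\|T_UW\|_\star\le\frac12\|W\|_\star$ on $\mathcal B_M$.*

*Proof.* Constants here are independent of $M$ and $L$. We first show that

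$$\|(D_0f)_k\|_{\tilde w}\le C\|f_k\|_{M+1}\qquad(k\ne\pm1). \tag{7}$$

Only $2\le|k|\le K$ needs proof. For $r\ge1$ we have $Rr\ge L^2$, so the first $L+2$ terms of the series for $e^{Rr}$ are negligible. Hence $w_{M+1}(r)$, $w_L(r)$ and $\chi_k(r)$ all equal $(1+o(1))e^{Rr}/(Rr^2)$ as $L\to\infty$, uniformly in $r\geq1$. It follows that the numerator of $(D_0f)_k$ is at most $C\|f_k\|_{M+1}w_{M+1}(|\xi|)$.

The denominator has modulus at least $2$ for $|\xi|\le1$, and at least $c/L$ outside the discs $|\xi\mp\mu_k|<1/L$. This proves (7) outside those discs. In the discs, $R(|\xi|-|\operatorname{Re}\xi|)\le1$, so the maximum principle for $e^{\mp R\xi}(D_0f)_k$ completes (7).

Now $T_UW=D_0f$, where $f=2g_2\alpha\mathbf e*W+V*W$ and $\|V\|_1\le CR^{-2}$. Since $\|\mathbf e\|_0=4/R$, (5) gives $\|f\|_{M+1}\le CR^{-1}\|W\|_\star$. By (7), the $\Pi^\perp$ part of $T_UW$ contributes at most $CM^{-1}\|W\|_\star$.

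Since $\Pi(\mathbf e*\Pi W)=0$, the norm of $\Pi f$ for the weight $w_{M+2}+Lw_{L+1}$ is at most $CMR^{-2}\|W\|_\star$. Dividing by $\xi^2$ and using (5),

$$\|\Pi T_UW\|_M\le C(M^{-1}+ML^{-1})\|W\|_\star .$$

Take $M$ large. ∎

**Lemma 6.** *(a) Suppose, with $\Lambda$ taken at $\varepsilon=0$, that*

$$U=\alpha\mathbf e+g_2\alpha^2(\Lambda^{-1}\mathbf e^2)\,\xi+O(\xi^2). \tag{8}$$

*Then $1-T_U$ is invertible on $\mathcal B_n/\mathcal B_{n+1}$ for $-1\le n<M$.*

*(b) On a domain of type $1$, and for large $R$, equation (E$_0$) has a solution $U^0\in\mathcal B$ with $U^0(0)=\alpha\mathbf e$.*

*Proof.* (a) The counterterms with $|k|\ge2$ are $O(\xi^L)$ and do not affect these quotients. For $n=-1$, $T_U$ acts as zero. For $n\ge0$, write

$$W=b\,\mathbf e\,\frac{\xi^n}{n!}+b'\frac{\xi^{n+1}}{(n+1)!},\qquad\Pi b'=0.$$

Then $T_U$ sends $(b,b')$ to

$$\Big(-\frac{\big[2g_2\alpha\,\mathbf e b'+b\alpha^2(2g_2^2\,\mathbf e\Lambda^{-1}\mathbf e^2+3g_3\mathbf e^3)\big]_1}{(n+1)(n+2)},\ \ 2g_2\alpha b\,\Lambda^{-1}\mathbf e^2\Big).$$

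For odd $n$, parity forces $b=0$ and this map is zero. For even $n$, eliminate $b'$. By (3) and $\gamma\alpha^2=2$, what remains of $1-T_U$ is multiplication by $1-\frac6{(n+1)(n+2)}\neq0$.

(b) Let $P$ be the two displayed terms of (8). By (3), the residual $D_0N_0(P)-P$ lies in $\mathcal B_1$. Using (a), correct $P$ successively by polynomials in $\mathcal B_1,\dots,\mathcal B_{M-1}$. A correction in $\mathcal B_n$ is $O(\xi^2)$ by parity, so the terms nonlinear in it lie in $\mathcal B_{n+1}$.

We obtain a polynomial $P$, with finitely many modes and independent of $R$, whose residual lies in $\mathcal B_M$. By (5), the residual has $\|\cdot\|_\star$-norm $O_M(R^{-M-1})$. Also $\|P-\alpha\mathbf e\|_1\le CR^{-2}+O_M(R^{-3})$, with $C$ independent of $M$. By Lemma 5, $D_0N_0$ is a contraction of the ball $\|U-P\|_\star\le R^{-2}$. ∎

**Proposition 7.** *Let $U^0$ solve (E$_0$) on a domain $\Omega(I,h)$ of type $K$. Suppose that $U^0(0)=\alpha\mathbf e$ and that $\|U^0\|_w<\infty$ for some weight $w=e^{R_0r}$. Fix $R$ large.*

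*For small $\varepsilon\in S(I)$, equation (6) has a unique solution $U(\varepsilon)$ in a fixed small ball about $U^0$. It is holomorphic in $\varepsilon$, and $\|U(\varepsilon)-U^0\|_0=O(\varepsilon)$. Its obstructions satisfy*

$$|c_k^{(n)}(\varepsilon)|\le C^{n+1}n!^2\qquad(n\ge0). \tag{9}$$

*Proof.* By (5) and the Schwarz lemma, Lemma 5 applies to $U^0$. Equation (E$_0$) gives (8). Hence $1-T$ is invertible on $\mathcal B$, where $T=T_{U^0}$.

Choose $h_1<h$ with $\Omega(I,h_1)$ still of type $K$. Write $\|\cdot\|_{(h')}$ for the norm $\|\cdot\|_0$ on $\Omega(I,h')$. The operators $*$, $D_\varepsilon$ and $(1-T)^{-1}$ commute with restriction, and their bounds are uniform for $h_1\le h'\le h$. Constants may now depend on $R$.

*Bounds on $\Theta_\varepsilon$.* Each of its two terms has the form $\varepsilon\int\mathsf n_k(t)H(\varepsilon t)\,dt$, along a ray on which $|\mathsf n_k(t)|\le C(1+|t|^{-1})e^{-c|t|}$. By (5),

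$$|H(\eta)|\le C\|f\|_0\|g\|_0\,w_0(|\xi|)\,e^{2R|\eta|}.$$

The pole of $\mathsf n_k$ at $0$ occurs only for even $k$, and then oddness gives an extra factor $|\eta|$ in this bound. Thus $\|\Theta_\varepsilon\|\le C|\varepsilon|$.

Differentiating radially in $\varepsilon$, the $i$-th derivative of the term is

$$\int\mathsf n_k(t)\big[\varepsilon t^iH^{(i)}(\varepsilon t)+i\,t^{i-1}H^{(i-1)}(\varepsilon t)\big]dt .$$

If $\xi\in\Omega(I,h')$ and $f,g$ are defined on $\Omega(I,h'+\delta)$, then $H$ is holomorphic within distance $\delta$ of the ray. Cauchy's estimates give, for $i\ge1$,

$$\|(\partial_\varepsilon^i\Theta_\varepsilon)(U,V)\|_{(h')}\le C^ii!^2\delta^{-i}\|U\|_{(h'+\delta)}\|V\|_{(h'+\delta)}. \tag{10}$$

*A Gevrey space.* Let $\mathcal G$ be the Banach space of holomorphic maps $S(I)\to\mathcal B$ with finite Nagumo-type norm

$$\|U\|_{\mathcal G}=\sum_{n\ge0}\frac{q^n}{n!^2}\sup_{\varepsilon}\sup_{h_1\le h'<h}(h-h')^n\|\partial_\varepsilon^nU\|_{(h')},$$

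where $q>0$ is small. By Leibniz's rule, $*$, $D_0$ and $(1-T)^{-1}$ are bounded on $\mathcal G$ uniformly in $q$ and $r_0$. Moreover $D_\varepsilon-D_0$ has norm $O(r_0+q)$.

In $\partial_\varepsilon^n[\Theta_\varepsilon(U,V)]$, consider the term with $i\ge1$, $a$ and $b$ derivatives on $\Theta$, $U$ and $V$. Apply (10) with $\delta=(h-h')i/n$, and use

$$\Big(\frac ni\Big)^i\Big(\frac n{n-i}\Big)^{n-i}\le e^i\binom ni,\qquad \frac1{n!^2}\,\frac{n!}{i!\,a!\,b!}\binom ni i!^2\le\frac1{a!^2\,b!^2}.$$

This bounds the bilinear norm of $\Theta$ on $\mathcal G$ by $Cr_0+\sum_{i\ge1}(eCq)^i=O(r_0+q)$.

*The fixed point.* With $U=U^0+W$, equation (6) becomes

$$W=(1-T)^{-1}\big[D_\varepsilon N_\varepsilon(U^0+W)-U^0-TW\big].$$

The right side is a polynomial in $W$ with bounded coefficients. Its constant and linear terms are $O(\varepsilon)$ in $\mathcal B$ and $O(r_0+q)$ in $\mathcal G$. It is therefore a contraction of a small ball in either space.

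Finally, evaluation at $\sqrt{\Lambda_k}$, for $2\le k\le K$, is bounded for $\|\cdot\|_{(h_1)}$ and holomorphic in a disc about $\varepsilon=0$. Since $N_\varepsilon(U)\in\mathcal G$, we obtain (9). ∎

## 4. Breathers extend to complex sectors

Let $u=u^{(j)}$ be as in Theorem 2. Estimates are uniform in $j$, and $o(1)$ refers to $j\to\infty$. Write

$$u=\varepsilon a+\varepsilon^2v,\qquad a=\Pi a,\quad v=\Pi^\perp v,\qquad y=\varepsilon x .$$

Primes on functions denote $\partial_y$. As in [7], we first use the energy for evolution in $x$.

**Lemma 8.** *We have $\rho=(\sqrt2+o(1))\varepsilon|a_1|$ and*

$$|a'|+|v|\le C|a|(1+|a|),\qquad|a''-a|\le C|a|^2(1+|a|). \tag{11}$$

*Proof.* The mean over $\tau$ of $u_x^2+\omega^2u_\tau^2-u^2-2\int_0^uN$ is independent of $x$, hence zero. Put $\rho_\perp=\|\Pi^\perp u\|_{H^1}$. Since $(\Pi u)^3$ has mean zero, the mean of $\int_0^uN$ is bounded by $C(\rho^2\rho_\perp+\rho^4)+o(1)\rho_\perp^2$. Therefore

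$$\|u_x\|_{L^2}+\rho_\perp\le C(|u_0|+\varepsilon\rho+\rho^2). \tag{12}$$

The zero mode is $u_0(x)=-\frac12\int e^{-|x-\tilde x|}N(u)_0(\tilde x)\,d\tilde x$, and $|N(u)_0|\le C\rho^2$. Hence $|u_0|\le C\bar\rho^2$, where

$$\bar\rho(x)=\max_{\tilde x}e^{-|x-\tilde x|/4}\rho(\tilde x).$$

Suppose the maximum is attained at $\tilde x\ne x$. At $\tilde x$ we then have $\bar\rho=\rho>0$ and $|\rho_x|=\rho/4$, while (12) gives $|\rho_x|=o(\rho)$. This is impossible, so $\bar\rho=\rho$ everywhere.

Now (12) gives the first two assertions. The last follows from $|N(u)_1|\le C(\rho\rho_\perp+\rho^3)$. ∎

Substitute

$$v=v^{[2]}+\varepsilon v^{[3]}+\tilde v,\qquad v^{[2]}=g_2\Lambda^{-1}a^2,\qquad v^{[3]}=\Lambda^{-1}\Pi^\perp(2g_2av^{[2]}+g_3a^3),$$

and put $z=(a,a',\tilde v)$. Equation (1) becomes

$$\begin{aligned}a''-a&=G_1, & G_1&=\Pi(2g_2av^{[2]}+g_3a^3+2g_2a\tilde v)+\varepsilon P_1(z),\\ \varepsilon^2\tilde v''+\Lambda\tilde v&=\varepsilon G_2, & G_2&=2g_2\Pi^\perp(a\tilde v)+\varepsilon P_2(z).\end{aligned} \tag{13}$$

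The $P_i$ are polynomials with uniformly bounded coefficients and no constant or linear terms. Let $z^0$ be given by $a=\alpha\mathbf e\operatorname{sech}y$ and $\tilde v=0$. By (3), it solves (13) up to errors $O(\varepsilon e^{-2|\operatorname{Re}y|})$ in $G_1$ and $G_2$, away from the poles of sech.

A solution on $\mathbb R$ with

$$|z(y)|\le C_1e^{-\frac23|\operatorname{Re}y|} \tag{14}$$

has a limit $a_\infty=\lim_{y\to+\infty}e^ya(y)$ and satisfies

$$\begin{aligned}a&=a_\infty e^{-y}+\int_y^\infty\sinh(\tilde y-y)\,G_1\,d\tilde y,\\ \tilde v_k&=\Lambda_k^{-1/2}\int_y^\infty\sin\frac{\sqrt{\Lambda_k}(\tilde y-y)}{\varepsilon}\,G_{2,k}\,d\tilde y\qquad(|k|\ge2),\\ \tilde v_0&=-\tfrac12\int e^{-|y-\tilde y|/\varepsilon}\,G_{2,0}\,d\tilde y.\end{aligned} \tag{15}$$

The equation for $a'$ is the derivative of the first line.

Use the norm $\sup|z(y)|/\varpi(\operatorname{Re}y)$, where

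$$\varpi(t)=\exp\Big(-\tfrac43t+J\int_t^\infty e^{-\frac23|r|}dr\Big).$$

This weight has bounded logarithmic derivative, and

$$\int_t^\infty e^{r-t}e^{-\frac23|r|}\varpi(r)\,dr\le\varpi(t)/J.$$

Hence, for fixed $a_\infty$ and on functions satisfying (14), the right side of (15) has Lipschitz constant at most

$$C/J+C_J\varepsilon\le\tfrac12, \tag{16}$$

if we take $J$ large and then $\varepsilon$ small.

**Lemma 9.** *Fix $C_1$ and $\theta\in\{0,\pm\pi/6\}$. For small $\varepsilon$, two solutions of (13) on $e^{i\theta}\mathbb R$ that satisfy (14) and have the same $a_\infty$ coincide.*

*Proof.* For $\theta=0$, their difference has finite norm by (15), so it vanishes by (16). For $\theta=\pm\pi/6$, every $\tilde v_k$ is obtained from $G_{2,k}$ by a two-sided kernel bounded by $Ce^{-|y-\tilde y|/2\varepsilon}$. The same argument applies. ∎

**Lemma 10.** *Suppose the breathers satisfy (14) on $[b,\infty)$, with $b$ bounded in $j$, and that $a_\infty=2\alpha\mathbf e$. Then $z=z^0+O(\varepsilon e^{-\frac43\operatorname{Re}y})$ there. If $b=-1$, then $z$ extends holomorphically, with this estimate, to $|\arg(y+1)|<\pi/4$.*

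*Proof.* By (11), $z$ is bounded on $[b-c,\infty)$ for a fixed $c>0$. There $\varepsilon^2\tilde v_0''-\tilde v_0=O(\varepsilon)$, so $\tilde v_0(b)=O(\varepsilon)$ by the maximum principle. Thus (15) holds on $[b,\infty)$, with its last line replaced by

$$\tilde v_0=\beta e^{-(y-b)/\varepsilon}-\tfrac12\int_b^ye^{-(y-\tilde y)/\varepsilon}G_{2,0}\,d\tilde y-\tfrac12\int_y^\infty e^{-(\tilde y-y)/\varepsilon}G_{2,0}\,d\tilde y$$

for a constant $\beta=O(\varepsilon)$, which we now keep fixed.

These equations also make sense for holomorphic functions on the sector, whose closure contains no pole of sech. Integrate along the segment from $b$ to $y$, and horizontally from $y$ to $\infty$.

On either domain (16) holds, and the right side moves $z^0$ by $O(\varepsilon)$. So there is a fixed point within $O(\varepsilon)$ of $z^0$. By (16) it equals $z$ on $[b,\infty)$. ∎

**Proposition 11.** *After translations, $u$ is even in $x$ and in $\tau$, and $a_\infty=(2\alpha+o(1))\mathbf e$. Moreover $z$ extends holomorphically to $|\operatorname{Im}y|<\frac12+|\operatorname{Re}y|$ and satisfies (14) there.*

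*Proof.* By (11), for a small fixed $\delta_0<\alpha$ we have $(|a_1|^2)''\ge\frac{16}9|a_1|^2$ wherever $|a_1|\le\delta_0$. Hence $\max|a_1|>\delta_0$. On a half-line where $|a_1|\le\delta_0$, comparison gives $|a_1|\le\delta_0e^{-2r/3}$, with $r$ the distance to the endpoint.

Put the last point where $|a_1|=\delta_0$ at $y=0$. By (11) and the first line of (15), $|(a_\infty)_1|=\delta_0+O(\delta_0^2)$. A translation in $\tau$ and a bounded translation in $y$ therefore make $a_\infty=2\alpha\mathbf e$.

Fix $b_0<0$. Let $b$ be the last point of $[b_0,\infty)$ where $|a_1|=2\alpha$, or $b=b_0$ if there is none. Lemma 10 gives $|a_1(b)|\le\alpha+o(1)$, so $b=b_0$. Thus Lemma 10 applies on every fixed right half-line.

Choose $b_0$ with $\alpha\operatorname{sech}b_0<\sigma\delta_0/2$. The single-bump condition at $y<b_0<0$ forces $|a_1(y)|\le\delta_0$. Hence (14) holds on all of $\mathbb R$.

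Lemma 9, applied to $u(x,\tau)$ and $u(x,-\tau)$, shows that $u$ is even in $\tau$. In particular $a_1$ is real. For $u(-x,\tau)$, the formula $a_\infty=-\frac12\int_{\mathbb R}e^yG_1\,dy$ and dominated convergence give $a_\infty=(2\alpha+o(1))\mathbf e$. Translate this reflected solution by $o(1)$ in $y$ to match $a_\infty$. Lemma 9 then shows that $u$ is even about a point $y=o(1)$.

Recentre at that point. Lemma 10 and evenness give the holomorphic extension. ∎

## 5. Proof of Theorem 2

**Step 1: identification on two tilted lines.** The strips $\Omega^\pm=\Omega(\{\pm\pi/6\},\frac12)$ have type $1$, so there are no obstructions. For some $R=R_1$, Lemma 6(b) and Proposition 7 give solutions $U^\pm(\varepsilon)$ of (E$_\varepsilon$) on them. These converge in $\mathcal B$ as $\varepsilon\to0^+$.

By Lemma 4(a), $u^\pm=\mathcal FU^\pm$ is an even solution of (1) for $y$ within distance $1$ of $e^{\mp i\pi/6}\mathbb R$. In the variable $\zeta=\xi/\varepsilon$,

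$$U^\pm=\alpha\mathbf e+O\big(\varepsilon(1+|\zeta|)e^{R_1\varepsilon|\zeta|}\big).$$

Shifting the $\zeta$-contour by $\frac23i$ or $-\frac23i$ gives

$$u^\pm=\varepsilon\alpha\mathbf e\operatorname{sech}y+O(\varepsilon^2e^{-\frac23|\operatorname{Re}y|}).$$

By Cauchy's estimate, (14) holds within distance $\frac12$ of the line. Shifting the contour for mode $1$ past $\zeta=i$ gives $a_\infty^\pm=2U_1^\pm(i\varepsilon)\mathbf e=(2\alpha+o(1))\mathbf e$.

Take $\varepsilon=\varepsilon_j$. For a complex $y_*=o(1)$, the translate $u^\pm(y+y_*)$ has the same $a_\infty$ as $u^{(j)}$. By Proposition 11 and Lemma 9, the two coincide on the line. Both $u^\pm$ and $u^{(j)}$ are even, so $u^\pm(y+y_*)=u^\pm(y-y_*)$. Comparing $a_\infty$ gives $e^{2y_*}=1$, so $y_*=0$.

**Step 2: filling the cone.** For $|\theta|\le\pi/6$, define near $e^{i\theta}\mathbb R$

$$U_k^{(j)}(\xi)=\frac{\mathrm{ch}_k(\xi)}{\pi}\int_{e^{-i\theta}\mathbb R}u_k^{(j)}(x)e^{-i\xi x}\,dx .$$

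By Proposition 11 and Cauchy's theorem, all these functions have the same germ at $0$. By Step 1 and Fourier inversion, it is also the germ of $U_k^\pm(\varepsilon_j)$. They therefore glue to a holomorphic function on

$$\Omega^*=\Omega([-\tfrac\pi6,\tfrac\pi6],\tfrac12),$$

of exponential growth for each fixed $j$. By analytic continuation, $U^{(j)}$ solves (E$_{\varepsilon_j}$) on $\Omega^*$.

On the sector $|\arg\xi|\le\pi/6$, apply Phragmén–Lindelöf to $e^{-2R_1\xi}U_k^{(j)}$ and to the differences of these functions for two values of $j$. Their boundary values are controlled by $U_k^\pm$. Sum over $k$ and use parity. We find that $U^{(j)}$ converges on $\Omega^*$ in the norm with weight $e^{2R_1r}$. The limit $U^0$ solves (E$_0$), and $U^0(0)=\alpha\mathbf e$.

**Step 3: the obstructions vanish identically.** Fix $K\ge2$. Choose small, nearby angles $0<\theta_1<\theta_2$ and a width $h$ so that $\Omega([\theta_1,\theta_2],h)\subset\Omega^*$ has type $K$. Take $\nu=(\theta_2-\theta_1)/3$. Apply Proposition 7 to $U^0$, with a common $R\ge4R_1$, for

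$$I=[\theta_1,\theta_2],\qquad I=\{\theta_1\},\qquad I=\{\theta_2\}.$$

For small positive $\varepsilon$, the first solution restricts to the other two, by uniqueness. Each obstruction $c_k$ is thus a single holomorphic function on $S(\{\theta_1\})\cup S(\{\theta_2\})$. This sector has opening greater than $\pi$.

By Step 2 and uniqueness, $U(\varepsilon_j)=U^{(j)}$ for large $j$. Hence $c_k(\varepsilon_j)=0$.

By (9), every derivative of $c_k$ has a limit at $0$. These limits vanish, since the zeros $\varepsilon_j$ accumulate at $0$. Taylor's formula then gives $|c_k(\varepsilon)|\le C^{n+1}n!\,|\varepsilon|^n$ for all $n$. Optimizing in $n$,

$$|c_k(\varepsilon)|\le C'e^{-c/|\varepsilon|}.$$

By Watson's lemma [1], a holomorphic function with this bound on a sector of opening greater than $\pi$ is zero. Thus $U(\varepsilon)$ solves (E$_\varepsilon$) throughout $S(\{\theta_2\})$, which contains all small positive imaginary $\varepsilon$.

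**Step 4: the resonances.** Let $m$ be large, $n=2m+K$ and $\varepsilon_*=i|s_{m,m+K}|^{1/2}$. As $m\to\infty$, we have $\varepsilon_*\to0$ and $in\varepsilon_*\to-\mu_K$. So for $\varepsilon$ near $\varepsilon_*$, the points $il\varepsilon$ with $1\le l\le n$ lie in $\Omega(\{\theta_2\},h)$. Put

$$b_{l,k}=2i\varepsilon\,U_k(il\varepsilon)\qquad(1\le l\le n,\ l\equiv k \bmod 2).$$

By Lemma 4(b), this sampling turns $\circledast$ into the product of series $\sum b_{l,k}e^{-l\varepsilon x+ik\tau}$, up to order $n$. Equation (E$_\varepsilon$) becomes

$$\big(k^2-1+(l^2-k^2)s\big)\,b_{l,k}=N(b)_{l,k}.$$

For nonreal $s$, the bracket vanishes only at $(l,k)=(1,\pm1)$. Induction on $l$ gives $b_{l,k}=0$ for $|k|>l$, and comparison with (2) gives

$$b_{n,-K}=b_{1,1}^{\,n}\,F_{m,m+K}(\varepsilon^2).$$

Both $b_{n,-K}$ and $b_{1,1}=2i\varepsilon(\alpha+O(\varepsilon))\ne0$ are holomorphic near $\varepsilon_*$. Hence $F_{m,m+K}$ has no pole at $s_{m,m+K}$. ∎

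## 6. Proof of Theorem 3

For each pair $(m,n)$ chosen below, set $s=s_{m,n}$ and work modulo $X^{m+1}$ and $Y^{n+1}$. All the other denominators $Q_{i,j}$ in (2) will be nonzero. So $F_{m,n}$ has a pole exactly when

$$\mathcal R:=[X^mY^n]N(F)\neq0 .$$

Let $p$ be a large prime, and let $\mathbb Z_{(p)}$ be the ring of rationals with denominator prime to $p$. Choose $\beta_1,\beta_2\in\mathbb C$ with

$$g_2=3(\beta_1+\beta_2),\qquad g_3=2(\beta_1-\beta_2)^2.$$

Let $E$ be the operator that multiplies a monomial by its degree. The series $A(X)=F(X,0)$ solves $E^2A=A+N(A)$, and substitution shows that

$$A=\frac X{(1-\beta_1X)(1-\beta_2X)}.$$

Put $\Delta=\beta_1\beta_2(\beta_1^2-\beta_2^2)$.

### 6.1 The case Δ = 0, which includes φ⁴

Scaling both $\beta_i$ by $c$ multiplies $F_{m,n}$ by $c^{m+n-1}$. So we may assume that $(\beta_1,\beta_2)$ is $(1,0)$, $(1,-1)$ or $(1,1)$. Take

$$(m,n)=(p-k,p),$$

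with $k=3$ for $(1,-1)$ and $k=2$ otherwise.

Then $s=(1-k^2)/(4pm)$ has $p$-adic valuation $-1$. So does $Q_{i,j}$ for $1\le i\le m$ and $1\le j<p$. Since $A$ has integer coefficients, induction gives

$$F_{i,j}\in p\,\mathbb Z_{(p)}\qquad(1\le i\le m,\ 1\le j<p). \tag{17}$$

In the row $j=p$ we have

$$Q_{i,p}=(i-m)(i-m-\kappa),\qquad m(m+\kappa)=p^2-1.$$

Here $\kappa>0$ and $\kappa\equiv k+1/k\pmod p$.

Put $W=\sum_{0<i<m}F_{i,p}X^i$. Apart from its constant term, $[Y^p]N(F)$ equals $N'(A)W+H$, where $H(X)$ involves only $A$ and the coefficients in (17). With $\tilde A=A(Y)$,

$$H\equiv[Y^p]\big(N(A+\tilde A)-N(\tilde A)\big)\pmod p .$$

Row $p$ of (2) reads

$$\big[(E-m)(E-m-\kappa)-N'(A)\big]W=H-\mathcal RX^m .$$

Let $\psi(X)$ solve $E(E+\kappa)\psi=N'(A)\psi$. Multiply the last equation by $\psi$ and take the coefficient of $X^m$. The left side gives zero, because $Q_{m-j,p}=j(j+\kappa)$. Therefore

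$$\psi(0)\,\mathcal R=[X^m]\,\psi H. \tag{18}$$

In our three cases $N'(A)$ is a reflectionless Pöschl–Teller potential, so $\psi$ is explicit. Put $t=X/(1-X)$, so that $E=t(1+t)\partial_t$. For $m=p-2$,

$$[X^m]t^j=\binom{m-1}{j-1}\equiv1,\,-3,\,6,\,-10\pmod p\qquad(j=1,2,3,4).$$

**The φ⁴ model, $\beta=(1,0)$.** Here $N=3u^2+2u^3$, $A=t$ and $N'(A)=6t(1+t)$. Take

$$\psi=12t^2+6(\kappa+2)t+(\kappa+1)(\kappa+2)\equiv12t^2+27t+\tfrac{63}4 .$$

Also

$$H\equiv[Y^p](6A\tilde A+6A^2\tilde A+6A\tilde A^2)=6t+6t^2+6(p-1)t\equiv6t^2.$$

Hence

$$[X^m]\psi H\equiv6\big(-120+162-\tfrac{189}4\big)=-\tfrac{63}2 .$$

By (18), $\mathcal R\equiv-2\pmod p$.

**The cubic equation, $\beta=(1,-1)$.** Here $N=8u^3$ and $A$ is odd, so $H\equiv24A^2=N'(A)$. We have $A^2=\tilde t(1+\tilde t)$ with $\tilde t=X^2/(1-X^2)$. So we may take the previous exact formula for $\psi$, with $t,\kappa$ replaced by $\tilde t,\kappa/2$. Since $m=p-3$ is even,

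$$[X^m]\psi H\equiv m(m+\kappa)[X^m]\psi=(p^2-1)(6m+3\kappa)\equiv8\pmod p .$$

**The quadratic equation, $\beta=(1,1)$.** Here $N=6u^2$ and $A=t(1+t)=\sum iX^i$. We need one more power of $p$. By (2) and (17), for $i\geq1$ and $1\le j<p$,

$$F_{i,j}\equiv\frac{12ij}{4ijs}=\frac3s\pmod{p^2}.$$

Since $\sum_{0<j<p}(p-j)\equiv0\pmod p$, these coefficients do not contribute to $H$ modulo $p^2$. Thus $H\equiv12pA=pN'(A)\pmod{p^2}$. Take

$$\psi=120t^3+60(\kappa+3)t^2+12(\kappa+2)(\kappa+3)t+(\kappa+1)(\kappa+2)(\kappa+3).$$

Then $[X^m]\psi\equiv720-990+297=27\pmod p$, and

$$[X^m]\psi H\equiv p\,m(m+\kappa)[X^m]\psi\equiv-27p\pmod{p^2}.$$

In all three cases $\mathcal R\ne0$ for every large prime $p$.

### 6.2 The case Δ ≠ 0

Take $(m,n)=(\frac{p-3}2,\frac{p+1}2)$ and $l=m+n=p-1$. Then

$$Q_{i,j}=(i+j)^2-1-\lambda ij,\qquad\lambda=4(1-s)=\frac{l^2-1}{mn},$$

and $\lambda$ has $p$-adic valuation $1$. For $2\le i+j<l$, the number $Q_{i,j}$ is a unit of $\mathbb Z_{(p)}$.

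For now, treat $\beta_1,\beta_2$ as indeterminates. Define $B(Z)=\sum_{j\ge2}B_jZ^j$ by

$$E^2B-B-N'(A)B=(E^2-E)A,\qquad A=A(Z)=\sum A_jZ^j.$$

The $B_j$ with $j<l$ lie in $\mathbb Z_{(p)}[\beta_1,\beta_2]$. Expanding (2) to first order in $\lambda$ gives, in degrees below $l$,

$$F\equiv A(Z)+\lambda XYZ^{-2}B(Z)\pmod{p^2},\qquad Z=X+Y.$$

Consequently, modulo $p^2$,

$$\begin{aligned}\mathcal R&\equiv\binom lm(l^2-1)A_l+\lambda\binom{l-2}{m-1}\big[(l^2-1)B_l-l(l-1)A_l\big]\\&=\lambda\binom{l-2}{m-1}(l^2-1)B_l .\end{aligned}$$

Since $EA$ solves the homogeneous equation for $B$,

$$E\big(EA\cdot EB-E^2A\cdot B\big)=\tfrac12E\big[(EA)^2\big]-(EA)^2 .$$

Take the coefficient of $Z^p$ modulo $p$. On the left only $p(p-2)B_l=(l^2-1)B_l$ survives. Hence

$$(l^2-1)B_l\equiv\sum_{0<i<p}i^2A_iA_{p-i}\equiv-2\beta_1\beta_2(\beta_1+\beta_2)(\beta_1-\beta_2)^{p-5}\pmod p. \tag{19}$$

The last step uses $A_i=(\beta_1^i-\beta_2^i)/(\beta_1-\beta_2)$ and the congruence

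$$\sum_{0<i<p}i^2Z^i\equiv E^2(1-Z)^{p-1}\equiv Z(1+Z)(1-Z)^{p-3}\pmod p .$$

Now restore the complex values of $\beta_1,\beta_2$. The ring $\mathbb Z[\beta_1,\beta_2,\Delta^{-1}]\subset\mathbb C$ is finitely generated. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$, and hence one to $\overline{\mathbb F}_p$ for every large $p$. By (19), the latter, extended to $\mathbb Z_{(p)}$-coefficients, sends $\mathcal R/p$ to a nonzero element. So $\mathcal R\ne0$.

This proves Theorem 3, and with it Theorem 1. ∎

## References

1. W. Balser, *From Divergent Power Series to Analytic Functions*, Lecture Notes in Math. 1582, Springer, 1994.
2. B. Birnir, H. P. McKean, A. Weinstein, The rigidity of sine-Gordon breathers, *Comm. Pure Appl. Math.* 47 (1994), 1043–1051.
3. P. Bonckaert, P. De Maesschalck, Gevrey normal forms of vector fields with one zero eigenvalue, *J. Math. Anal. Appl.* 344 (2008), 301–321.
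4. J. Denzler, Nonpersistence of breather families for the perturbed sine Gordon equation, *Comm. Math. Phys.* 158 (1993), 397–430.
5. J. Denzler, Second order nonpersistence of the sine Gordon breather under an exceptional perturbation, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 12 (1995), 201–239.
6. G. Fodor, P. Forgács, Z. Horváth, M. Mezei, Computation of the radiation amplitude of oscillons, *Phys. Rev. D* 79 (2009), 065002.
7. O. M. L. Gomide, M. Guardia, T. M. Seara, C. Zeng, On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting, *Invent. Math.* 240 (2025), 661–777.
8. S. Kichenassamy, Breather solutions of the nonlinear wave equation, *Comm. Pure Appl. Math.* 44 (1991), 789–818.
9. M. Kowalczyk, Y. Martel, Asymptotic analysis of small energy breathers for the nonlinear Klein-Gordon equation, arXiv:2511.20553.
10. K. U. Kristiansen, Improved Gevrey-1 estimates of formal series expansions of center manifolds, arXiv:2410.08088.
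11. K. U. Kristiansen, P. Szmolyan, Analytic weak-stable manifolds in unfoldings of saddle-nodes, *Nonlinearity* 38 (2025), 025019.
12. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, *Ann. of Math.* 196 (2022), 567–778.
13. H. Segur, M. D. Kruskal, Nonexistence of small-amplitude breather solutions in φ⁴ theory, *Phys. Rev. Lett.* 58 (1987), 747–750.
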